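# Compact hypercomplex manifolds with holonomy SL(n,ℍ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct compact hypercomplex manifolds whose Obata holonomy group equals $SL(n,\mathbb H)$, for $n=15,18,20,21$ and all $n\ge 23$. They are nilmanifolds, and their Lie algebras disprove Gorginyan's conjecture that every nilpotent hypercomplex Lie algebra is $\mathbb H$-solvable. We also give compact examples with holonomy $GL(n,\mathbb H)$ for every $n\ge2$, and with restricted holonomy $SL(n,\mathbb H)$ for every $n\geq4$.

## 1. Introduction

A hypercomplex manifold of dimension $4n$ carries integrable complex structures $I,J,K$ with $IJ=K=-JI$. They are parallel for a unique torsion-free connection, the Obata connection [Ob], whose holonomy lies in $GL(n,\mathbb H)$. This group and its commutator subgroup $SL(n,\mathbb H)$ both appear in the classification of irreducible holonomies of torsion-free connections [MS].

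That classification is local. Verbitsky [V, §3.1] raised the problem of which subgroups of $GL(n,\mathbb H)$ occur on *compact* manifolds, singling out $SL(n,\mathbb H)$.

### Previous results

Soldatenkov [So] proved that $SU(3)$ has Obata holonomy $GL(2,\mathbb H)$. Brienza, Fowdar, Gentili and Vezzoni [BFGV] found a structure on $SU(5)$ with holonomy $GL(6,\mathbb H)$.

Many compact manifolds have holonomy *contained in* $SL(n,\mathbb H)$. They include all hypercomplex nilmanifolds, by Barberis, Dotti and Verbitsky [BDV], and simply connected examples of Swann [Sw]. Certain Joyce manifolds have restricted holonomy contained in $SL(n,\mathbb H)$ [BFGV]. On 2-step nilmanifolds the holonomy algebra is always abelian, by Andrada, Barberis and Brienza [ABB]. To my knowledge, no compact example with holonomy or restricted holonomy *equal to* $SL(n,\mathbb H)$ was known for any $n\ge2$.

A related problem concerns nilpotent Lie algebras $\mathfrak g$. Salamon [Sa] proved that $[\mathfrak g,\mathfrak g]+I[\mathfrak g,\mathfrak g]\neq\mathfrak g$ for every complex structure $I$. For a hypercomplex structure, write $\mathbb HU=U+IU+JU+KU$, and set
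$$\mathfrak g_0^{\mathbb H}=\mathfrak g,\qquad \mathfrak g^{\mathbb H}_{k+1}=\mathbb H[\mathfrak g_k^{\mathbb H},\mathfrak g_k^{\mathbb H}].$$
The algebra is *$\mathbb H$-solvable* if this sequence reaches $0$. Gorginyan [G1] conjectured that every nilpotent hypercomplex Lie algebra is $\mathbb H$-solvable. This was proved for abelian hypercomplex structures [AV], for Obata-flat nilmanifolds [G2], and for 2-step algebras [ABB].

### New results

**Theorem A.** *Let $n\in\{15,18,20,21\}$ or $n\ge23$. There is a compact nilmanifold $\Gamma\backslash G$ of dimension $4n$ with an invariant hypercomplex structure such that:*

1. *the holonomy group and the restricted holonomy group of the Obata connection both equal $SL(n,\mathbb H)$;*
2. *the Lie algebra of $G$ satisfies $\mathbb H[\mathfrak g,\mathfrak g]=\mathfrak g$.*

*In particular, the $\mathbb H$-solvability conjecture is false.*

Let $\mathrm{Nil}^{d}$ denote a compact quotient of the $d$-dimensional real Heisenberg group by a lattice.

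**Theorem B.**

1. *For every $n\ge2$, the manifold $S^3\times \mathrm{Nil}^{4n-3}$ has a hypercomplex structure with Obata holonomy $GL(n,\mathbb H)$.*
2. *For every $n\ge4$, the manifold $S^1\times S^3\times S^3\times \mathrm{Nil}^{4n-7}$ has a hypercomplex structure with restricted Obata holonomy $SL(n,\mathbb H)$.*

We do not decide whether $SL(n,\mathbb H)$ is the full holonomy group of a compact manifold for the finitely many $n\geq 2$ omitted from Theorem A.

### The idea

The starting point is the work of Andrada and Dileo [AD] on abelian almost 3-contact Lie algebras. These split as $\langle\xi_1,\xi_2,\xi_3\rangle\oplus\mathfrak h$, where $\mathfrak h$ has a quaternionic structure $\varphi_1,\varphi_2,\varphi_3$. The brackets with the Reeb vectors $\xi_i$ are encoded by a number $\delta$, a vector $\mathcal Z\in\mathfrak h$ and an endomorphism $\psi$ of $\mathfrak h$:
$$[\xi_i,\xi_j]=2\delta\xi_k-\varphi_k\mathcal Z,\qquad [\xi_i,X]=-\varphi_i\psi X .$$
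That paper also constructs central extensions by 2-cocycles invariant under all the $\varphi_i$.

We combine the two mechanisms. We make a one-dimensional central extension by an invariant cocycle, and use the new central vector to complete $\xi_1,\xi_2,\xi_3$ to a quaternionic line. Geometrically this is an instanton twist in the sense of Joyce [J] and Swann [Sw]. The tensors $\mathcal Z$ and $\psi$ prevent this line from being parallel, and the cocycle prevents $\mathfrak h$ from being parallel.

Applied to the algebra $\mathfrak{so}(3)\ltimes\mathbb H^m$ of [AD], this gives Theorem B. For Theorem A we take $\delta=0$ and $\mathcal Z\ne0$, and drop the abelian condition. The main task is then to make the Lie algebra nilpotent while its connection acts irreducibly.

## 2. Two general lemmas

We write $\mathbf i,\mathbf j,\mathbf k$ for the quaternion units. For $x,y\in\operatorname{Im}\mathbb H$ we have $xy=-\langle x,y\rangle+x\times y$. The Lie algebra $\mathfrak{sl}(n,\mathbb H)$ consists of the elements of $\mathfrak{gl}(n,\mathbb H)$ with zero real trace, and it is simple. The groups $SL(n,\mathbb H)$ and $GL(n,\mathbb H)$ are connected.

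**Lemma 1.** *Let $\mathfrak g$ be a real Lie algebra which is also a right $\mathbb H$-vector space. Let $\Lambda:\mathfrak g\to\operatorname{End}_{\mathbb H}(\mathfrak g)$ be a real linear map with*
$$\Lambda_XY-\Lambda_YX=[X,Y].\tag{1}$$
*Let $G$ be the simply connected group of $\mathfrak g$, and let $\Gamma\subset G$ be a discrete subgroup. Then $IX=-X\mathbf i$, $JX=-X\mathbf j$, $KX=-X\mathbf k$ define a hypercomplex structure on $\Gamma\backslash G$.*

*Let $\mathfrak l$ be the Lie algebra generated by $\Lambda(\mathfrak g)$. The Obata holonomy algebra is the ideal of $\mathfrak l$ generated by the operators*
$$R(X,Y)=[\Lambda_X,\Lambda_Y]-\Lambda_{[X,Y]}.$$
*The full holonomy group lies in the connected group with Lie algebra $\mathfrak l$.*

*Proof.* Set $\nabla_XY=\Lambda_XY$ on left-invariant fields. This connection is torsion-free and preserves $I,J,K$. Hence these structures are integrable and $\nabla$ is their Obata connection.

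By the Nomizu–Wang theorem [KN, Ch. II, Theorem 11.8], the holonomy algebra is the smallest subspace that contains all $R(X,Y)$ and is stable under all $[\Lambda_X,\cdot\,]$. This is the stated ideal.

In the global invariant frame of $\Gamma\backslash G$, parallel transport along any path solves a linear differential equation with coefficients in $\mathfrak l$. This gives the last assertion. ∎

The next bracket is a special case of Tits's construction [T]. Relation (2) is what makes it hypercomplex.

**Lemma 2.** *Let $N$ be a real vector space with a commutative associative product $ab$, a skew-symmetric bilinear product $\{a,b\}$, and a linear map $D:N\to\operatorname{End}N$. Put*
$$[a,b]=D_ab-D_ba+\{a,b\}.\tag{2}$$
*Assume that:*

- **(a)** *$[\,,]$ is a Lie bracket, and $D$ is a representation of it by derivations of the commutative product;*
- **(b)** *$[a,\{b,b'\}]=\{D_ab,b'\}+\{b,D_ab'\}$;*
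- **(c)** *$\{ab,b'\}+\{bb',a\}+\{b'a,b\}=0$ and $D_{\{a,b\}}=0$.*

*Then $\mathfrak g=N\otimes\mathbb H$ is a Lie algebra with the following brackets, where $x,y\in\operatorname{Im}\mathbb H$:*
$$\begin{aligned}
[a\otimes1,b\otimes1]&=[a,b]\otimes1,\\
[a\otimes1,b\otimes x]&=D_ab\otimes x,\\
[a\otimes x,b\otimes y]&=ab\otimes(x\times y)+\langle x,y\rangle\{a,b\}\otimes1 .
\end{aligned}\tag{3}$$
*Identify $\operatorname{End}_{\mathbb H}\mathfrak g$ with $\operatorname{End}N\otimes\mathbb H$ by $(\phi\otimes q)(b\otimes q')=\phi b\otimes qq'$. Then (1) holds for*
$$\Lambda_{a\otimes x}=\mu_a\otimes x,\qquad \Lambda_{a\otimes1}=\lambda_a\otimes1,$$
*where $\mu_ab=\tfrac12(ab-\{a,b\})$ and $\lambda_ab=D_ab+\mu_ba$.*

*Proof.* Conditions (a) and (b) give the Jacobi identity whenever one argument lies in $N\otimes1$. For imaginary $x,y,y'$, the double bracket $[[a\otimes x,b\otimes y],b'\otimes y']$ equals
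$$abb'\otimes((x\times y)\times y')+\det(x,y,y')\{ab,b'\}\otimes1+\langle x,y\rangle D_{\{a,b\}}b'\otimes y'.$$
Its cyclic sum vanishes by (c) and the Jacobi identity for the cross product.

For the three brackets in (3), equation (1) follows respectively from
$$\lambda_ab-\lambda_ba=[a,b],\qquad \lambda_ab-\mu_ba=D_ab,$$
$$\mu_ab\otimes xy-\mu_ba\otimes yx=ab\otimes(x\times y)+\langle x,y\rangle\{a,b\}\otimes 1 .\qquad ∎$$

## 3. The nilpotent Lie algebras

Fix integers $d_1\ge d_2\ge3$.

### 3.1. Linear data

Let $B=t\mathbb R[t]/(t^{d_1+1})$, with basis $t,\dots,t^{d_1}$. Let $W$ have basis
$$u^s_k,\ v^s_k\qquad(s=1,2,\quad 0\le k<d_s).$$
We set $u_k^s=v_k^s=0$ for $k\ge d_s$. Define a symplectic form on $W$ by
$$\omega(u^s_k,v^s_l)=-\omega(v^s_l,u^s_k)=1\quad\text{if }k+l=d_s-1,$$
with all other pairings of basis vectors zero.

Let $c$ be the shift: $cu_k^s=u^s_{k+1}$ and $cv_k^s=v_{k+1}^s$. Define $p\in\operatorname{End}W$ by
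$$pu^s_{d_s-2}=-v_0^s,\qquad pu^s_{d_s-1}=v_1^s,\qquad pv^1_{d_1-1}=u_0^2,\qquad pv^2_{d_2-1}=-u_0^1,$$
and by $p=0$ on the other basis vectors.

For $f\in B$, write its derivative as $f'=\sum_{k=0}^{d_1-1}f_kt^k$, and put $\dot f=f'(c)\in\operatorname{End}W$. Since $c^{d_1}=0$, the operators $f(c)$ and $\dot f$ are well defined, and
$$(fg)^{\cdot}=f(c)\dot g+g(c)\dot f.\tag{4}$$
Finally, define operators $\beta_f,\alpha_f$ on $W$, linear in $f$, by
$$\beta_fu_k^s=f_{d_s-2}\,v_k^s-f_{d_s-1}\,v^s_{k+1},\qquad\beta_fv_k^s=0,\qquad \alpha_f=\beta_f+p\dot f-\dot fp .$$

**Lemma 3.** *For all $f,g\in B$:*

1. *$p^2=0$, $\;pcW=pW$, and $cW+pW=W$.*
2. *With respect to $\omega$, the operators $c,p$ are self-adjoint and $\alpha_f,\beta_f$ are skew-adjoint.*
3. *$\alpha_t=\beta_t=0$, $\;\beta_f\beta_g=0$, and $[\beta_f,c]=0$.*
4. *$[p,\beta_f]=p\dot fp$. Consequently $p\alpha_f=\beta_fp$ and $\alpha_fp=p\beta_f$.*
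5. *$[\alpha_f,\alpha_g]=0$ and $\alpha_f^6=0$.*

*Proof.* We omit the index $s$ when it is fixed.

(1) The image of $p$ is spanned by the vectors $u_0^s,v_0^s,v_1^s$. These are killed by $p$ because $d_s\ge3$. The vectors $u_0^s,v_0^s$ span a complement of $cW$. All three assertions follow.

(2) The assertion for $c$ is immediate. The bilinear form $\omega(p\,\cdot,\cdot)$ equals $1$ on the pairs $(u^s_{d_s-2},u^s_{d_s-1})$ and $(v^1_{d_1-1},v^2_{d_2-1})$. It equals $-1$ on the reversed pairs and $0$ on all other pairs of basis vectors. So this form is skew, which means that $p$ is self-adjoint.

The form $\omega(\cdot,\beta_f\,\cdot)$ is symmetric, since its only possibly nonzero entries $\omega(u_k,\beta_fu_l)$ depend only on $k+l$. So $\beta_f$ is skew-adjoint. A commutator of self-adjoint operators is skew-adjoint, so $\alpha_f$ is too.

(3) For $f=t$ we have $f'=1$, and $d_s-2\ge1$. The assertions now follow from the definitions.

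(4) Since $\beta_fpu_k=0$, we have
$$[p,\beta_f]u_k=f_{d-2}\,pv_k-f_{d-1}\,pv_{k+1}.$$
For $k=d-1$ this is $f_{d-2}\,pv_{d-1}=p\dot fv_1$. For $k=d-2$ it is $-f_{d-1}\,pv_{d-1}=-p\dot fv_0$. For other $k$ it is zero. In each case it equals $p\dot fpu_k$.

Next, $[p,\beta_f]v_k=-\beta_fpv_k$, and $pv_k$ lies in the span of $u_0^1,u_0^2$. So it suffices to observe that
$$-\beta_fu_0=-f_{d-2}v_0+f_{d-1}v_1=p\dot fu_0 .$$
The two consequences follow from $p^2=0$.

(5) Using parts 3 and 4,
$$\begin{aligned}
\alpha_f\alpha_g&=(\beta_f+p\dot f)(\beta_g+p\dot g-\dot gp)-\dot f\beta_gp\\
&=[\,p,\ \beta_f\dot g+\beta_g\dot f\,]-p\dot f\dot gp .
\end{aligned}$$
This is symmetric in $f$ and $g$. It also expresses $\alpha_f^2$ as a sum of terms that begin or end with $p$. Since $\alpha_f^2p=p\beta_f^2=0$ and $p\alpha_f^2=\beta_f^2p=0$, we get $\alpha_f^2\alpha_f^2\alpha_f^2=0$. ∎

### 3.2. The bracket

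Put $N=B\oplus W$, of dimension
$$n=3d_1+2d_2.$$
For $f,g\in B$ and $w,w'\in W$, keep the product $fg$ of $B$ and define
$$\begin{gathered}
fw=f(c)w,\qquad ww'=0,\\
\{f,g\}=0,\qquad\{f,w\}=p\dot fw,\qquad\{w,w'\}=\omega(w,w')\,t,\\
D_fg=0,\qquad D_fw=\beta_fw,\qquad D_wf=\dot fpw,\qquad D_ww'=0 .
\end{gathered}\tag{5}$$
The commutative product is associative because $W$ is a $B$-module.

**Proposition 4.** *These data satisfy the hypotheses of Lemma 2.*

*Proof.* We use Lemma 3 throughout.

**(a)** Formula (2) gives
$$[f,g]=0,\qquad[f,w]=\alpha_fw,\qquad[w,w']=\omega(w,w')t .$$
The element $t$ is central because $\alpha_t=0$. The $\alpha_f$ commute and are skew-adjoint, so the Jacobi identity holds.

We have $D_fD_g=0$, $D_wD_{w'}=0$ and $D_t=0$. Both $[D_f,D_w]$ and $D_{[f,w]}$ vanish on $W$, and
$$[D_f,D_w]g=\beta_f\dot gpw=\dot gp\alpha_fw=D_{[f,w]}g .$$
Thus $D$ is a representation. The operator $D_f$ is a derivation because $\beta_f$ commutes with $c$. The operator $D_w$ is a derivation by (4).

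**(b)** The identity is skew in $b,b'$. Both sides vanish if all three arguments lie in $B$, or all lie in $W$. The remaining cases are:

| $(a;b,b')$ | left side | right side |
|---|---|---|
| $(f;g,w)$ | $\alpha_fp\dot gw$ | $p\dot g\beta_fw$ |
| $(f;w,w')$ | $0$ | $\big(\omega(\beta_fw,w')+\omega(w,\beta_fw')\big)t$ |
| $(w;f,g)$ | $0$ | $-p\dot g\dot fpw+p\dot f\dot gpw$ |
| $(w;f,w')$ | $\omega(w,p\dot fw')t$ | $\omega(\dot fpw,w')t$ |

The first row holds by parts 3 and 4 of Lemma 3. The second and fourth hold by part 2. The third holds because polynomials in $c$ commute.

**(c)** For $(f,g,w)$, the cyclic sum is
$$p\big((fg)^{\cdot}-\dot fg(c)-\dot gf(c)\big)w=0$$
by (4). For $(f,w,w')$, it is
$$\big(\omega(f(c)w,w')+\omega(f(c)w',w)\big)t=0,$$
because $f(c)$ is self-adjoint. In the other cases every term vanishes.

Finally, each $\{a,b\}$ lies in $\mathbb Rt+pW$. We have $D_t=0$, and $D_{pw}=0$ because $p^2=0$. ∎

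Let $\mathfrak g=N\otimes\mathbb H$ be the resulting hypercomplex Lie algebra. In the language of the introduction, the Reeb vectors are $t\otimes\mathbf i,\ t\otimes\mathbf j,\ t\otimes\mathbf k$, the added central vector is $t\otimes1$, and $\mathcal Z=t^2\otimes1$.

**Proposition 5.** *The Lie algebra $\mathfrak g$ is nilpotent, and $\mathbb H[\mathfrak g,\mathfrak g]=\mathfrak g$.*

*Proof.* The vector $z=t\otimes1$ is central. The quotient $\mathfrak g/\mathbb Rz$ is the semidirect product of $(B\otimes\mathbb H)/\mathbb Rz$ with the abelian ideal $W\otimes\mathbb H$. The Lie algebra $B\otimes\mathbb H$ is nilpotent, because $B\otimes1$ is central in it and $B^{d_1+1}=0$. By Engel's theorem, it remains to show that each
$$X=f\otimes1+\sum_r g_r\otimes x_r\qquad(f,g_r\in B,\ x_r\in\operatorname{Im}\mathbb H)$$
acts nilpotently on $W\otimes\mathbb H$.

By (3) and (5),
$$\begin{aligned}
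[X,w\otimes1]&=\alpha_fw\otimes1-\sum_r\dot g_rpw\otimes x_r,\\
[X,w\otimes y]&=\beta_fw\otimes y+\sum_rg_r(c)w\otimes(x_r\times y)+\sum_r\langle x_r,y\rangle\,p\dot g_rw\otimes1 .
\end{aligned}$$
Since $p\alpha_f=\beta_fp$ and $p^2=0$, the operator $\operatorname{ad}X$ preserves the flag
$$V_1=\ker p\otimes1\ \subset\ V_2=V_1\oplus(W\otimes\operatorname{Im}\mathbb H)\ \subset\ V_3=W\otimes\mathbb H .$$
On $V_1$ and $V_3/V_2$ it is induced by $\alpha_f$, which is nilpotent. On $V_2/V_1$ it preserves the filtration by the subspaces $c^kW\otimes\operatorname{Im}\mathbb H$. On the successive quotients of that filtration it is induced by the nilpotent operator $\beta_f\otimes1$, since the $g_r$ have no constant term. Hence $\mathfrak g$ is nilpotent.

By (3), $[\mathfrak g,\mathfrak g]$ contains all $ab\otimes\mathbf k$ and all $\{a,b\}\otimes1$. The products $ab$ span $B^2+cW$, and the elements $\{a,b\}$ span $\mathbb Rt+pW$. Together they span $N$, by Lemma 3(1). Thus $\mathbb H[\mathfrak g,\mathfrak g]=\mathfrak g$. ∎

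## 4. The holonomy

**Proposition 6.** *The Lie algebra $\mathfrak l$ generated by $\Lambda(\mathfrak g)$ is*
$$\mathfrak{sl}(n,\mathbb H)=(\mathfrak{sl}(N)\otimes1)\oplus(\operatorname{End}N\otimes\operatorname{Im}\mathbb H).$$

*Proof.* **Step 1: $\mathfrak l\subset\mathfrak{sl}(n,\mathbb H)$.** We need $\operatorname{tr}\lambda_a=0$ for all $a$. The operator $\lambda_w$ maps $B$ to $W$ and $W$ to $B$, so it is traceless. The operator $\lambda_f$ acts on $B$ as multiplication by $f/2$, which is nilpotent. It acts on $W$ as
$$\tfrac12f(c)+\beta_f+\tfrac12p\dot f.$$
The first term is nilpotent. The other two map the span of the $u$'s into the span of the $v$'s and conversely. So $\lambda_f$ is traceless.

**Step 2: a Jordan algebra.** Let
$$\mathcal S=\{\phi\in\operatorname{End}N:\ \phi\otimes\operatorname{Im}\mathbb H\subset\mathfrak l\}.$$
Since $[\phi\otimes\mathbf i,\chi\otimes\mathbf i]=-[\phi,\chi]\otimes1$, it suffices to prove that $\mathcal S=\operatorname{End}N$.

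Write $\phi\circ\chi=\phi\chi+\chi\phi$. The identity $[\phi\otimes\mathbf i,\chi\otimes\mathbf j]=(\phi\circ\chi)\otimes\mathbf k$ and its cyclic versions show that $\mathcal S$ is closed under $\circ$. It is therefore also closed under the triple product
$$\phi\chi\theta+\theta\chi\phi=\tfrac12\big((\phi\circ\chi)\circ\theta+(\chi\circ\theta)\circ\phi-(\phi\circ\theta)\circ\chi\big).\tag{6}$$
It contains the operators $\nu_a=2\mu_a$. By (5), these satisfy
$$\nu_fg=fg,\qquad\nu_wf=(f(c)+p\dot f)w,\qquad\nu_ww'=-\omega(w,w')t.\tag{7}$$

**Step 3: four matrix units.** Put $e_0=t$, $e_1=u_0^1$ and $e_2=u_0^2$. Let $E_{kl}$ send $e_l$ to $e_k$ and kill all other vectors of our basis of $N$. By (7),
$$P:=\nu_{v^1_{d_1-1}}=E_{01}+E_{20},\qquad Q:=\nu_{v^2_{d_2-1}}=E_{02}-E_{10}.$$
We compute
$$P^2=E_{21},\quad Q^2=-E_{12},\quad P\circ Q=E_{22}-E_{11},\quad E_{12}\circ E_{21}=E_{11}+E_{22}.$$
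Hence $E_{11},E_{12},E_{21},E_{22}\in\mathcal S$.

**Step 4: $\mathcal S$ acts irreducibly on $N$.** Let $U\ne0$ be an invariant subspace. It is also invariant under $E_{00}=QP+E_{11}$.

First, $U\not\subset B$. Indeed, suppose $0\ne f\in U\cap B$, and let $f_kt^k$ be the lowest nonzero term of $f'$. For $w=v^1_{d_1-1-k}$, formula (7) gives $\nu_wf=f_ku_0^2\in U$.

So $U$ contains some $f+w$ with $w\neq0$. For every $w'\in W$,
$$E_{00}\nu_{w'}(f+w)=-\omega(w',w)t.$$
As $\omega$ is nondegenerate, $t\in U$. Applying $\nu_t$ repeatedly gives $B\subset U$. Hence, for every $w\in W$, the subspace $U$ contains
$$\nu_w(t^2)-\nu_{cw}(t)=pcw\qquad\text{and}\qquad\nu_w(t)=cw+pw .$$
By Lemma 3(1), it contains $pW$, then $cW$, and so all of $W$. Thus $U=N$.

**Step 5: $\mathcal S=\operatorname{End}N$.** For $a\in N$ and $\ell\in N^*$, write $a\ell$ for the operator $b\mapsto\ell(b)a$. Let $e_1^*$ be the coordinate functional of $e_1$, and put
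$$\mathcal R=\{\ell\in N^*:e_1\ell\in\mathcal S\}.$$
Then $e_1^*\in\mathcal R$. The identities
$$E_{21}\circ(e_1\ell)=e_2\ell+\ell(e_2)E_{11},\qquad E_{12}\circ(e_2\ell)=e_1\ell+\ell(e_1)E_{22}$$
show that $\ell\in\mathcal R$ if and only if $e_2\ell\in\mathcal S$.

Let $\phi\in\mathcal S$ and $\ell\in\mathcal R$. If $\ell(e_k)=0$ for some $k\in\{1,2\}$, then (6) gives
$$e_k(\ell\phi)=E_{kk}(e_k\ell)\phi+\phi(e_k\ell)E_{kk}\in\mathcal S,$$
so $\ell\phi\in\mathcal R$. An arbitrary $\ell\in\mathcal R$ is the sum of $\ell(e_1)e_1^*$ and $\ell-\ell(e_1)e_1^*$. These lie in $\mathcal R$ and vanish on $e_2$ and $e_1$ respectively. Hence $\mathcal R\phi\subset\mathcal R$ for all $\phi\in\mathcal S$, and Step 4 gives $\mathcal R=N^*$.

The transpose of $\mathcal S$ is also closed under $\circ$, acts irreducibly, and contains the four matrix units. The same argument therefore shows that $ae_1^*\in\mathcal S$ for all $a\in N$. Finally,
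$$a\ell=(ae_1^*)\circ(e_1\ell)-\ell(a)E_{11}\in\mathcal S$$
for all $a$ and $\ell$. These operators span $\operatorname{End}N$. ∎

**Proof of Theorem A.** The Lie algebra $\mathfrak g$ is nilpotent, and its structure constants in the given basis are integers. By Malcev's criterion [Ma], its simply connected group $G$ has a cocompact lattice $\Gamma$.

By Lemma 1 and Proposition 6, the holonomy group of $\Gamma\backslash G$ lies in $SL(n,\mathbb H)$, and its Lie algebra is an ideal of the simple algebra $\mathfrak{sl}(n,\mathbb H)$. If this ideal were zero, $\Lambda$ would be a Lie algebra homomorphism. Then $\mathfrak l=\Lambda(\mathfrak g)$ would be nilpotent, contradicting Proposition 6. So the ideal is all of $\mathfrak{sl}(n,\mathbb H)$, which proves part 1. Part 2 is Proposition 5.

It remains to list the dimensions. For fixed $d_1$, the number $n=3d_1+2d_2$ takes the values
$$3d_1+6,\ 3d_1+8,\ \dots,\ 5d_1.$$
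The choices $d_1=3,4$ give $15,18,20$. For $d_1\ge5$ we have $3(d_1+2)+6\le5d_1+2$, so successive ranges of the same parity leave no gap. We therefore obtain every odd $n\ge21$ and every even $n\ge24$. ∎

## 5. Proof of Theorem B

Let $r\in\{1,2\}$, $m\ge r$ and $n=r+m$. Choose a surjection $\pi:\{1,\dots,m\}\to\{1,\dots,r\}$, and let $m_s=|\pi^{-1}(s)|$. In this section $\mathfrak g$ is the right $\mathbb H$-vector space with basis $z_1,\dots,z_r,w_1,\dots,w_m$. Choose nonzero real numbers $a_s$ and put $Z=\sum_s a_sz_s$.

**The manifold.** For $x,y\in\operatorname{Im}\mathbb H$ and $q,q'\in\mathbb H$, define
$$[z_sx,z_sy]=z_s(xy-yx),\qquad[z_{\pi(l)}x,w_lq]=-w_lqx,$$
$$[w_lq,w_lq']=2\operatorname{Re}(\bar q\,\mathbf i\,q')\,Z .$$
The $z_s$ are central, and all remaining brackets vanish. The form $\operatorname{Re}(\bar q\,\mathbf i\,q')$ on $\mathbb H$ is symplectic and invariant under right multiplication by unit quaternions. So $\mathfrak g$ is the Lie algebra of
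$$G=\mathbb R^{r-1}\times\big(\mathrm{Heis}^{4m+1}\rtimes Sp(1)^r\big).$$
Taking a product lattice $\Gamma$ in $\mathbb R^{r-1}\times\mathrm{Heis}^{4m+1}$ gives
$$\Gamma\backslash G\cong(S^1)^{r-1}\times \mathrm{Nil}^{4m+1}\times(S^3)^r .$$

**The connection.** Let $z_s^*,w_l^*$ be the quaternionic coordinate functionals. For such a functional $\zeta$ and $X\in\mathfrak g$, write $X\zeta$ for the $\mathbb H$-linear map $Y\mapsto X\zeta(Y)$. Define
$$\Lambda_{z_s}=z_sz_s^*+\sum_{\pi(l)=s}w_lw_l^*,\qquad\Lambda_{z_sx}=z_sx\,z_s^*,$$
$$\Lambda_{w_lq}=w_lq\,z_{\pi(l)}^*+Z\bar q\,\mathbf i\,w_l^* .$$
Equation (1) follows by substitution, using $\bar q\,\mathbf i\,q'-\bar q'\,\mathbf i\,q=2\operatorname{Re}(\bar q\,\mathbf i\,q')$. So Lemma 1 applies.

**The algebra $\mathfrak l$.** Fix $l$, and let $s=\pi(l)$. Write $A_q=w_lq\,z_s^*$ and $C_q=Z\bar q\,\mathbf i\,w_l^*$, so that $\Lambda_{w_lq}=A_q+C_q$. Since $z_s^*(Z)=a_s$, we find
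$$H:=[\Lambda_{w_l},\Lambda_{w_l\mathbf i}]=2a_s\,w_lw_l^*-2Zz_s^*,\qquad[H,A_q+C_q]=4a_s(A_q-C_q).$$
Hence $A_q,C_q\in\mathfrak l$. For every $s'$ we then have
$$[\Lambda_{z_{s'}x},C_q]=a_{s'}\,z_{s'}x\bar q\,\mathbf i\,w_l^*\in\mathfrak l.$$

Thus $\mathfrak l$ contains the elementary matrices, with arbitrary quaternionic entry, from any $w_l$ to any $z_{s'}$, and from $z_{\pi(l)}$ to $w_l$. These arrows form a strongly connected directed graph on the basis. Commutators along simple paths give all off-diagonal elementary matrices, and these generate $\mathfrak{sl}(n,\mathbb H)$. So $\mathfrak l\supset\mathfrak{sl}(n,\mathbb H)$.

**The holonomy.** The curvature operator $R(w_l,w_l\mathbf i)=H+2\Lambda_Z$ has diagonal entry $4a_s$ at $w_l$ and $0$ at $z_s$. It is therefore not a real scalar. The holonomy algebra is an ideal of $\mathfrak l$ containing this operator, so it contains $\mathfrak{sl}(n,\mathbb H)$.

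It equals $\mathfrak{sl}(n,\mathbb H)$ exactly when
$$\operatorname{tr}_{\mathbb R}R(X,Y)=-\operatorname{tr}_{\mathbb R}\Lambda_{[X,Y]}$$
vanishes for all $X,Y$. Otherwise it equals $\mathfrak{gl}(n,\mathbb H)$. The commutator $[\mathfrak g,\mathfrak g]$ is spanned over $\mathbb R$ by the vectors $z_sx$, $w_lq$ and $Z$. The operators $\Lambda_{z_sx}$ and $\Lambda_{w_lq}$ are traceless, while
$$\operatorname{tr}_{\mathbb R}\Lambda_Z=4\sum_sa_s(m_s+1).$$

For $r=1$ this is nonzero. The holonomy group is then $GL(n,\mathbb H)$, for every $n\ge2$.

For $r=2$, choose $a_1=m_2+1$ and $a_2=-(m_1+1)$. The trace vanishes, so the restricted holonomy group is $SL(n,\mathbb H)$, for every $n\ge4$. ∎
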